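\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Fork}{\operatorname{Fork}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Reduce}{\texttt{reduce}}
\newcommand{\Solve}{\texttt{solve}}
\newcommand{\Update}{\texttt{update}}
\newcommand{\Search}{\texttt{search}}

\begin{document}

\title{A Uniform Polynomial-Time Algorithm for Constraints\\
with a Hidden Mal'tsev Polymorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Constraints with a Mal'tsev polymorphism generalize systems of linear equations, and they can be solved efficiently once the polymorphism is known. It has been an open problem whether such a polymorphism can be found, or dispensed with, in polynomial time when the constraint language is part of the input. In this paper we settle both questions. We give a deterministic polynomial-time algorithm which takes any finite relational structure and either outputs a Mal'tsev polymorphism or correctly reports that there is none. Hence a single algorithm solves all Mal'tsev constraint satisfaction problems, in time polynomial in the sizes of both the instance and the language. The proof is a domain reduction that never consults the polymorphism. A chain condition shows that, over the whole recursion, only polynomially many subproblems have to be solved by reduction.
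\end{abstract}

\section{Introduction}

The complexity of a constraint satisfaction problem (CSP) over a fixed finite language is determined by the polymorphisms of the language \cite{Bulatov,Zhuk}. Many of the algorithms behind this classification compute with the polymorphisms. This costs nothing when the language is fixed. When the language is part of the input, the polymorphisms must be found first.

A \emph{template} $\Gamma=(B;R_1,\ldots,R_t)$ consists of a nonempty finite set $B$ and relations on $B$ of arbitrary positive arities. The set and the relations are given as lists, and $\|\Gamma\|$ is their total length. An \emph{instance} over $\Gamma$ has a set $V$ of variables and a list of constraints $((x_1,\ldots,x_r),R)$, where $R$ is a relation of $\Gamma$. A \emph{solution} is a map $s:V\to B$ with $(s_{x_1},\ldots,s_{x_r})\in R$ for every constraint. An operation $\mu:B^3\to B$ is \emph{Mal'tsev} if
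\[
\mu(a,a,b)=\mu(b,a,a)=b,\qquad\text{for all $a,b\in B$.}
\]
It \emph{preserves} $R$ if applying it coordinatewise to three tuples of $R$ always gives a tuple of $R$. It is a \emph{polymorphism} of $\Gamma$ if it preserves $R_1,\ldots,R_t$.

For example, $a-b+c$ is a Mal'tsev polymorphism of any system of linear equations over a finite field. More generally, $ab^{-1}c$ preserves all cosets of subgroups of powers of a finite group, which are the constraints of the subgroup problems of Feder and Vardi \cite{FV}. Mal'tsev polymorphisms also matter for counting: the counting CSP of a template without one is \#P-hard \cite{BDcount}. Dyer and Richerby \cite{DR} characterized the templates that have one by a property called \emph{strong rectangularity}.

We study two problems. The \emph{recognition problem}, also called the metaproblem, is to decide whether a given $\Gamma$ has a Mal'tsev polymorphism. The \emph{uniform problem} is to solve a given instance over a given $\Gamma$, under the promise that $\Gamma$ has one.

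\medskip
\noindent\textbf{Algorithms that are given the operation:}\\
Bulatov and Dalmau \cite{BD} solve Mal'tsev constraints by maintaining a small generating set of the solutions. Dyer and Richerby \cite{DR} gave a variant based on \emph{frames}, and Idziak, Markovi\'c, McKenzie, Valeriote and Willard \cite{IMMVW} extended the method to edge polymorphisms. These algorithms create new tuples by applying the operation, so they need its table. The table is itself a solution of a CSP, the \emph{indicator instance} \cite{JCG}, whose constraints are again Mal'tsev. The natural approach to recognition is therefore circular.

\medskip
\noindent\textbf{Algorithms that are not given the operation:}\\
Recognition is known to be in P for digraphs \cite{Kazda,CEJN}. Carbonnel \cite{Carb1,Carb2} showed the same for \emph{conservative} Mal'tsev polymorphisms, which always return one of their arguments. Chen and Larose \cite{CL} studied metaproblems systematically. They showed that, for conditions such as ours, uniform algorithms are closely tied to algorithms that construct the polymorphism, and they left the Mal'tsev case open. Bodirsky and Wei\ss{} \cite{BW} can find a Mal'tsev polymorphism under the promise that $\Gamma$ is preserved by $a-b+c$ for some abelian group. They also showed that it is NP-complete to recognize polymorphisms of the special form $ab^{-1}c$. The best general bound we know is due to Bodirsky \cite{Bod}. He solves the uniform problem, for the much larger class of templates with a Taylor polymorphism, in time $|B|^{O(|B|)}$ times a polynomial in the input size.

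\medskip
In this paper we prove that the recognition problem and the uniform problem are both solvable in deterministic polynomial time. There is no restriction on the domain size, the arities or the number of relations. For Mal'tsev templates this removes the exponential dependence on $|B|$. It covers, in particular, coset constraints over an arbitrary finite group whose multiplication table is withheld. The exponent of our algorithm is a large absolute constant, which we do not try to optimize. We make no claim about edge or Taylor polymorphisms.

\subsection{Intuition of the Algorithm: Domain Reduction}

Our method resembles, and is named after, the \emph{domain reduction} of Cai and Chen \cite{CC}, which they used to evaluate partition functions of directed graphs. Their weight matrix splits into blocks. They introduce variables that record which block is used, group the assignments by the values of these variables, and obtain a problem over a smaller domain. The number of rounds is at most the domain size. The price is an infinite family of derived weights, which has to be controlled by a separate finiteness argument.

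A binary relation with a Mal'tsev polymorphism also splits into blocks, and these can be seen without knowing the polymorphism. Consider a variable $v$ with domain $\{1,2,3,4\}$, Boolean variables $x_1,x_2,x_3$, and the three constraints
\[
x_1=0\iff v\in\{1,2\},\qquad x_2=0\iff v\in\{1,3\},\qquad x_3=0\iff v\in\{1,4\}.
\]
Let $\mu$ be any Mal'tsev operation that preserves them. The first constraint cuts the domain of $v$ into the blocks $\{1,2\}$ and $\{3,4\}$, and $\mu$ must respect this partition. Let $\bar v\in\{0,1\}$ record the block of $v$. After fixing $(\bar v,x_1,x_2,x_3)$, no variable has more than two values left. The choices that contain a solution form the relation
\[
Z=\big\{(\bar v,x_1,x_2,x_3): \bar v=x_1\ \text{ and }\ x_1+x_2+x_3\equiv0 \pmod 2\big\}.
\]
Here $x_1$ is determined by $x_2$ and $x_3$ together, and by neither alone. This gives away the hidden operation. Indeed, $(x_1,x_2,x_3)$ can be $(a,a,0)$, $(b,b,0)$ or $(c,b,b+c)$. By the Mal'tsev identities alone, $\mu$ sends these three tuples to $(\mu(a,b,c),a,b+c)$. Hence $\mu(a,b,c)=a+b+c$ on the domain of $x_1$.

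Our reduction parallels that of \cite{CC} with the two halves exchanged. There, the assignments inside a choice of blocks form a direct product, and the recursion continues on the block variables. Here, we compute the relation $Z$ among the block variables directly, and the recursion continues inside the blocks. Recursing inside blocks is also the pattern of the linear step of Zhuk's algorithm \cite{Zhuk}, which takes its blocks from a known algebra. Two obstacles remain.
\begin{enumerate}
\item There are exponentially many choices of blocks, and we have no operation with which to generate $Z$ from a few of them.
\item The recursion can be as deep as the domain is large, and each call makes polynomially many calls. The smaller instances also use new relations, drawn from a family for which we have no polynomial bound.
\end{enumerate}
The first obstacle is overcome by turning the example into a general principle.

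\begin{theo}[Informal]
Given a solver for smaller domains, one can either compute $Z$ in polynomial time, or shrink a domain, or merge some blocks. In the first case, every block variable is unconstrained, or is a function of one other block variable, or reveals the hidden operation on its own domain.
\end{theo}

\subsection{Proof Sketch}

We first rewrite the template with binary relations over a set $D$ of size $d\le\|\Gamma\|$. The \emph{width} of an instance is the largest size of the domain of a variable. The proof then has two steps.

In the first step we reduce width $k$ to polynomially many instances of width $k-1$. We add the constraints one at a time and keep an explicit description of $Z$. The effect of a new constraint on a tuple of $Z$ depends only on a label that takes at most $k^2$ values, and the solver for width $k-1$ computes this label. To find all labels we move around in $Z$. Our moves are applications of the hidden operation, but their results can be worked out from the Mal'tsev identities and the tables revealed so far.

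In the second step we remove the exponential growth of the recursion. For each $k$ we keep a list $L_k$ of relations and a Mal'tsev operation $m_k$ that preserves them. It need not be the hidden operation. An instance of width $k$ whose relations are preserved by $m_k$ is solved at once by the Bulatov--Dalmau algorithm, with no recursion. Otherwise we add an offending relation to $L_k$ and recompute $m_k$. The indicator instance for this task again has width at most $k$, so the first step applies to it. Each recomputation strictly shrinks the set of Mal'tsev operations that preserve $L_k$. This set is closed under the hidden operation, and chains of such sets are short. So there are at most $d^5$ recomputations for each $k$ \emph{during the entire run}, and the costs of the levels add up instead of multiplying.

Using an operation already found to solve the next indicator instance is an idea of Carbonnel \cite{Carb2}, who applied it to conservative languages. The bound on chains is the one that underlies the learnability of Mal'tsev relations \cite{BCD,IMMVW}. What is new is the reduction of width without the operation, and the use of the chain bound to share work among all branches of the recursion.

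\section{Preliminaries}

We write $[n]=\{1,\ldots,n\}$. For a tuple $z$ and a set $J$ of coordinates, $z_J$ is the restriction of $z$ to $J$, and $\pr_JZ=\{z_J:z\in Z\}$. The tuple $z[i\leftarrow b]$ is $z$ with its $i$th coordinate replaced by $b$.

Let $Q_1,\ldots,Q_n$ be nonempty sets of size at most $d$, each with a Mal'tsev operation. We denote all these operations by $\mu$ and let them act coordinatewise on products. A set is \emph{closed}, or \emph{$\mu$-closed}, if $\mu$ preserves it. Intersections, products and projections of closed sets are closed. So are singletons, since $\mu(a,a,a)=a$.

A \emph{congruence} of a closed set $Z$ is an equivalence relation on $Z$ that is closed as a subset of $Z\times Z$. Its classes, which we call \emph{blocks}, are closed, and $\mu$ induces a Mal'tsev operation on the set of blocks. A map $\varphi$ on $Z$ is \emph{compatible} if $\varphi(\mu(z,z',z''))$ depends only on $\varphi(z)$, $\varphi(z')$ and $\varphi(z'')$. Coordinate maps are compatible, and a tuple of compatible maps is compatible.

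\begin{lemm}[Blocks]\label{blocks}
Let $T\subseteq X\times Y$ be closed, and let $T(x)=\{y:(x,y)\in T\}$. Any two of the sets $T(x)$ are equal or disjoint. The map $x\mapsto T(x)$ is compatible on the projection of $T$ to $X$.
\end{lemm}
\begin{proof}
If $y\in T(x)\cap T(x')$ and $y'\in T(x)$, then $(x',y')=\mu((x',y),(x,y),(x,y'))\in T$. This proves the first claim. If $y_i\in T(x_i)=T(x_i')$ for $i\in[3]$, then $T(\mu(x_1,x_2,x_3))$ and $T(\mu(x'_1,x'_2,x'_3))$ both contain $\mu(y_1,y_2,y_3)$, so they are equal.
\end{proof}

\begin{defi}[Fork and frame]
Let $Z\subseteq Q_1\times\cdots\times Q_n$ be nonempty and closed. For $i\in[n]$ and $J\subseteq[n]\setminus\{i\}$, let
\[
\Fork_Z(i,J)=\big\{(z_i,z_i'): z,z'\in Z\ \text{and}\ z_J=z'_J\big\}.
\]
A \emph{frame} of $Z$ lists, for each $i\in[n]$ and each $(a,b)\in\Fork_Z(i,[i-1])$, one pair $(u,u')\in Z^2$ with $u_{[i-1]}=u'_{[i-1]}$, $u_i=a$ and $u_i'=b$. We call it an \emph{$i$-pair}.
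\end{defi}

A frame has at most $nd^2$ pairs. When $n=0$, the set $Z$ consists of the empty tuple and its frame is empty. The relation $\Fork_Z(i,J)$ is closed, and it can only grow when $J$ shrinks. By Lemma~\ref{blocks} applied to $\pr_{J\cup\{i\}}Z$, it is a congruence of $\pr_iZ$, and
\begin{equation}\label{forkblock}
\text{for every $z\in Z$, the block of $z_i$ is }\ \{z_i':z'\in Z,\ z_J'=z_J\}.
\end{equation}

The next three lemmas are essentially due to Bulatov and Dalmau \cite{BD}; see also \cite{BCD,DR}. Since the dependence on $d$ matters here, we prove them in Appendix~\ref{app:frames}.

\begin{lemm}[Chains]\label{chains}
For $n\ge1$, a strictly decreasing chain of nonempty closed subsets of $Q_1\times\cdots\times Q_n$ has at most $nd^2$ members.
\end{lemm}

\begin{lemm}\label{known}
Suppose we are given the tables of $\mu$, a frame of $Z$, and a black box for a compatible map $\varphi$ on $Z$ with at most $q$ values. With $\operatorname{poly}(n,d,q)$ steps and calls to the black box, we can do the following.
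\begin{enumerate}
\item[(a)] Find $W\subseteq Z$ with $|W|\le q$ and $\varphi(W)=\varphi(Z)$.
\item[(b)] Given a membership test for a set $S$ such that $Z'=\varphi^{-1}(S)$ is closed, find a frame of $Z'$ or report that $Z'$ is empty.
\end{enumerate}
\end{lemm}

\begin{lemm}\label{bd}
Given an instance and the table of a Mal'tsev operation that preserves all its relations, we can find a solution or report that none exists, in time polynomial in the total input size.
\end{lemm}

\begin{defi}[Binary instance and width]
A \emph{binary instance} $I$ over a set $D$ has a set $V$ of variables, a domain $A_x\subseteq D$ for each $x\in V$, and a list of constraints $(x,y,R)$ with $R\subseteq D^2$. We allow $x=y$. A solution has $s_x\in A_x$ for all $x$, and $(s_x,s_y)\in R$ for all constraints. The \emph{width} of $I$ is $\max_x|A_x|$. We say that $I$ is \emph{$\mu$-closed} if all the sets $A_x$ and $R$ are $\mu$-closed.

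The \emph{effective relations} of $I$ are the sets $R\cap(A_x\times A_y)$, one for each constraint, and the sets $\{(a,a):a\in A_x\}$, one for each variable.
\end{defi}

The effective relations define the same solutions as $I$, so Lemma~\ref{bd} applies to any Mal'tsev operation that preserves them. If $I$ is $\mu$-closed and has width at most $k$, they are $\mu$-closed and both their projections have size at most $k$.

\section{Main Theorems}

\begin{theo}[Recognition]\label{recognition}
There is a deterministic algorithm which, given any template $\Gamma$, outputs a Mal'tsev polymorphism of $\Gamma$ or correctly reports that none exists. Its running time is polynomial in $\|\Gamma\|$.
\end{theo}

\begin{theo}[Uniformity]\label{uniformity}
There is a deterministic algorithm which, given any template $\Gamma$ that has a Mal'tsev polymorphism and any instance $I$ over $\Gamma$, outputs a solution of $I$ or correctly reports that none exists. Its running time is polynomial in $\|\Gamma\|+\|I\|$.
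\end{theo}

An identity is \emph{linear} if each side is a variable or a single operation symbol applied to variables.

\begin{coro}\label{linear}
Fix a finite set $\Sigma$ of linear identities. One can decide in polynomial time whether a given template has both a Mal'tsev polymorphism and polymorphisms that satisfy $\Sigma$. In particular, one can decide in polynomial time whether it has a \emph{minority} polymorphism, that is, one with $m(a,a,b)=m(a,b,a)=m(b,a,a)=b$.
\end{coro}

The rest of this section derives these statements from one key lemma.

\subsection{Reducing the Width: \Reduce$(I)$}

\begin{lemm}[Domain Reduction]\label{reduction}
There is a deterministic oracle algorithm \Reduce{} with the following property. Let $\mu$ be a Mal'tsev operation on a set $D$, let $k\ge2$, and let $I$ be a $\mu$-closed binary instance over $D$ of width at most $k$. Suppose the oracle decides the satisfiability of $\mu$-closed binary instances over $D$ of width at most $k-1$. Then, given $I$ but not $\mu$, the algorithm finds a solution of $I$ or reports that none exists. It makes only queries of the kind just described. It takes $\operatorname{poly}(|D|+\|I\|)$ steps, where the polynomial does not depend on $k$ or $\mu$.
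\end{lemm}

We prove Lemma~\ref{reduction} in Appendices~\ref{app:present} and~\ref{app:reduce}.

\subsection{Proof of Theorem~\ref{recognition}}

On any set, the \emph{default operation} sends $(a,b,c)$ to $c$ if $a=b$, and to $a$ otherwise. It is Mal'tsev.

We first pass to binary relations. Let $D$ be the disjoint union of $B$ and of the sets $\{(j,u):u\in R_j\}$ for $j\in[t]$. Let $\Gamma'$ be the template on $D$ with the relations
\[
\{(b,b):b\in B\}\qquad\text{and}\qquad P_{j,i}=\big\{((j,u),u_i):u\in R_j\big\},
\]
where $i$ ranges over the coordinates of $R_j$. A Mal'tsev polymorphism of $\Gamma$ extends to one of $\Gamma'$: apply it coordinatewise inside the copy of each $R_j$, and use the default operation on triples that meet more than one part of $D$.

Conversely, let $m$ be a Mal'tsev polymorphism of $\Gamma'$. Then $m$ preserves $B$. For $u,u',u''\in R_j$, preservation of the relations $P_{j,i}$ shows that $m((j,u),(j,u'),(j,u''))=(j,w)$, where $w\in R_j$ and $w_i=m(u_i,u_i',u_i'')$ for all $i$. So $m$ restricts to a Mal'tsev polymorphism of $\Gamma$.

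It therefore suffices to treat $\Gamma'$. Let $d=|D|$; we may assume $d\ge2$. Until the last paragraph of the proof, we assume that $\Gamma'$ has a Mal'tsev polymorphism $\mu$. It is fixed for the analysis and is never used by the algorithm.

\subsubsection{The Algorithm}

For each $k\in\{2,\ldots,d\}$ we store a list $L_k$ of binary relations on $D$ and an operation $m_k$. They are global variables and are never reset. Initially $L_k$ is empty and $m_k$ is the default operation. Whenever $m_k$ is not being recomputed, the following condition will hold.
\begin{itemize}
\item[\textbf{C$_k$:}] Every relation in $L_k$ is $\mu$-closed, and both its projections have size at most $k$;\\
$m_k$ is a Mal'tsev operation on $D$ that preserves every relation in $L_k$.
\end{itemize}

The \emph{indicator instance} $\Ind(L_k)$ has a variable for each triple $\tau\in D^3$. For each $R\in L_k$ and all $(a,a'),(b,b'),(c,c')\in R$, it has the constraint $((a,b,c),(a',b',c'),R)$. The domain $A_\tau$ is given by the first rule that applies:
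\begin{enumerate}
\item If $\tau=(a,a,b)$ or $\tau=(b,a,a)$, then $A_\tau=\{b\}$.
\item If some projection of a relation in $L_k$ contains all three entries of $\tau$, then $A_\tau$ is the first such projection.
\item Otherwise $A_\tau=\{\tau_1\}$.
\end{enumerate}

Suppose the first line of \textbf{C$_k$} holds. Then $\Ind(L_k)$ is $\mu$-closed and has width at most $k$. Every solution of it is the table of a Mal'tsev operation that preserves $L_k$. A solution exists: the triples under rule 3 occur in no constraint, and we can give every other triple $\tau$ the value $\mu(\tau)$.

We now define two families of procedures. The procedure $\Solve_1$ checks the unique assignment, if there is one, of an instance of width at most $1$. For $k\ge2$:
\begin{itemize}
\item $\Update_k(R)$: Append $R$ to $L_k$. Run \Reduce{} on $\Ind(L_k)$, with $\Solve_{k-1}$ as the oracle. Replace $m_k$ by the solution found.
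\item $\Solve_k(I)$: While some effective relation $R$ of $I$ is not preserved by $m_k$, call $\Update_k(R)$. Then solve $I$ by Lemma~\ref{bd}, using $m_k$.
\end{itemize}
The main program is: while some relation $R$ of $\Gamma'$ is not preserved by $m_d$, call $\Update_d(R)$; then output $m_d$.

\subsubsection{Correctness and Running Time}

We prove three statements together by induction on $k$.
\begin{enumerate}
\item[(i)] If $R$ is $\mu$-closed and has projections of size at most $k$, then $\Update_k(R)$ terminates and restores \textbf{C$_k$}.
\item[(ii)] In any sequence of such calls in which each $R$ is not preserved by the current $m_k$, there are fewer than $d^5$ calls.
\item[(iii)] $\Solve_k$ terminates and is correct on every $\mu$-closed instance of width at most $k$.
\end{enumerate}
For $k=1$ only (iii) is needed, and it is clear. Let $k\ge2$.

By induction, $\Solve_{k-1}$ is a correct oracle for Lemma~\ref{reduction}. It changes only the data of levels below $k$, and its yes/no answers do not depend on those data. Since $\Ind(L_k)$ is satisfiable, $\mu$-closed and of width at most $k$, Lemma~\ref{reduction} gives (i).

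For (ii), let $M(L)\subseteq D^{D^3}$ be the set of all Mal'tsev operations on $D$ that preserve every relation in $L$. Suppose these relations are $\mu$-closed. Then $\mu\in M(L)$. Moreover, if $f,g,h\in M(L)$, then
\[
\tau\mapsto\mu\big(f(\tau),g(\tau),h(\tau)\big)
\]
preserves $L$, and it is Mal'tsev because $\mu(b,b,b)=b$. Thus $M(L)$ is a nonempty $\mu$-closed set of tuples with $d^3$ coordinates. Each call in the sequence removes the current $m_k$ from $M(L_k)$ and adds nothing to it. By Lemma~\ref{chains}, there are fewer than $d^3\cdot d^2$ calls.

Finally, the calls made by $\Solve_k$ meet the conditions of (i) and (ii). So its loop ends, and Lemma~\ref{bd} gives (iii).

The calls made by the main program also meet these conditions, so it outputs a Mal'tsev polymorphism of $\Gamma'$. Since $L_k$ is never reset, all the calls to $\Update_k$ in the entire run form a single sequence as in (ii). Hence there are at most $d^6$ calls to \Update{} at all levels together.

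Every indicator instance has $d^3$ variables and at most $d^5\cdot d^6$ constraints. So there is a polynomial $p_1$, independent of $k$, such that a call to \Update{} takes at most $p_1(d)$ steps outside its calls to \Solve. In particular it makes at most $p_1(d)$ such calls, each on an instance of size at most $p_1(d)$. By (ii) and Lemma~\ref{bd}, there is a polynomial $p_2$ such that each of these calls takes at most $p_2(d)$ steps outside its own calls to \Update. Every call to \Solve{} is made inside some call to \Update. The total time is therefore at most
\[
d^6\,p_1(d)\,\big(1+p_2(d)\big),
\]
plus the polynomial time that the main program spends on its tests.

It remains to drop the assumption that $\mu$ exists. We run the algorithm for the number of steps just computed, and check whether it has output a Mal'tsev polymorphism of $\Gamma'$. If it has not, including when it reaches an undefined step or runs out of time, we report that none exists. By the analysis above, this report is correct. \qed

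\subsection{Proof of Theorem~\ref{uniformity} and Corollary~\ref{linear}}

For Theorem~\ref{uniformity}, find a Mal'tsev polymorphism by Theorem~\ref{recognition} and apply Lemma~\ref{bd}.

For Corollary~\ref{linear}, first find a Mal'tsev polymorphism $m$, and reject if there is none. Form an instance with a variable $(f,\tau)$ for each symbol $f$ of $\Sigma$, of arity $r$ say, and each $\tau\in B^r$. For each relation $R$ of $\Gamma$ and each choice of $r$ tuples of $R$, one $R$-constraint says that $f$ maps them into $R$. Each substitution of elements of $B$ into a linear identity gives an equality between two variables, or a prescribed value for one variable, or a condition on elements of $B$ that we test directly. This instance has polynomial size because $\Sigma$ is fixed, and $m$ preserves all its relations. Its solutions are exactly the polymorphisms that satisfy $\Sigma$, so Lemma~\ref{bd} applies. The last claim follows because every minority operation is Mal'tsev. \qed

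\appendix

\section{Proof of Lemmas~\ref{chains}, \ref{known} and~\ref{bd}}\label{app:frames}

Fix a frame of a nonempty closed set $Z$. A \emph{$j$-move} is a map $y\mapsto\mu(y,u,u')$, where $(u,u')$ is a $j$-pair of the frame. It maps $Z$ into $Z$, and it leaves the first $j-1$ coordinates unchanged because $u$ and $u'$ agree there. For $z\in Z$, let $Z\langle z,i\rangle$ be the set of tuples of $Z$ that agree with $z$ on $[i-1]$.

\begin{lemm}\label{moves}
The tuples reachable from $z\in Z$ by $j$-moves with $j\ge i$ are exactly those of $Z\langle z,i\rangle$.
\end{lemm}
\begin{proof}
These moves stay inside $Z\langle z,i\rangle$. Let $w\in Z\langle z,i\rangle$, and suppose we have reached a tuple $y$ that agrees with $w$ on $[j-1]$, where $j\ge i$. The frame has a $j$-pair $(u,u')$ with $u_j=y_j$ and $u_j'=w_j$. Then $\mu(y,u,u')$ agrees with $w$ on $[j]$. The lemma follows by induction on $j$.
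\end{proof}

\begin{proof}[Proof of Lemma~\ref{chains}]
Let $Z'\subseteq Z$ be nonempty and closed. Then $\Fork_{Z'}(i,[i-1])\subseteq\Fork_Z(i,[i-1])$ for all $i$. If equality holds for all $i$, then a frame of $Z'$ is a frame of $Z$. Its moves preserve $Z'$, so Lemma~\ref{moves} with $z\in Z'$ and $i=1$ gives $Z'=Z$. Hence $\sum_i|\Fork_Z(i,[i-1])|$ drops at every step of a strictly decreasing chain. This sum lies between $1$ and $nd^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{known}]
The case $n=0$ is trivial. For $z\in Z$, $i\in[n]$ and a compatible map $\psi$, define $\Search(z,i,\psi)$ as follows. Start with $W=\{z\}$. Apply every $j$-move with $j\ge i$ to every member of $W$, and add a result to $W$ whenever it has a new $\psi$-value. Stop when nothing can be added. By compatibility, the $\psi$-value after a move depends only on the move and on the $\psi$-value before it. So Lemma~\ref{moves} gives $\psi(W)=\psi(Z\langle z,i\rangle)$. The cost is polynomial in $n$, $d$ and the number of values of $\psi$.

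Let $z$ be any tuple in the frame. Then $\Search(z,1,\varphi)$ proves (a), and it also decides whether $Z'$ is empty.

For (b), fix $i$ and let $\psi(y)=(\varphi(y),y_i)$, which has at most $qd$ values. The run $\Search(z,1,\psi)$ finds, for each $a\in\pr_iZ'$, a tuple $u\in Z'$ with $u_i=a$. For each $b$, the run $\Search(u,i,\psi)$ then finds a tuple $u'\in Z'$ that agrees with $u$ on $[i-1]$ and has $u_i'=b$, if one exists. By \eqref{forkblock} applied to $Z'$, these pairs $(u,u')$ form a frame of $Z'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{bd}]
Let $B$ be the domain and $n$ the number of variables. For any $o\in B^n$, the pairs $(o[i\leftarrow a],o[i\leftarrow b])$ form a frame of $B^n$. We impose the constraints one after another. For a constraint $((x_1,\ldots,x_r),R)$ and for $h=1,\ldots,r$ in turn, apply Lemma~\ref{known}(b) with
\[
\varphi(z)=(z_{x_1},\ldots,z_{x_h})\qquad\text{and}\qquad S=\pr_{[h]}R.
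\]
At that moment the first $h-1$ entries of $\varphi(z)$ already lie in $\pr_{[h-1]}R$, so $\varphi$ has at most $|B|(|R|+1)$ values. We end with a frame of the solution set, or find that this set is empty.
\end{proof}

\section{Computing with a Partly Known Operation}\label{app:present}

In this section $Q_x$, for $x\in V$, are nonempty sets of size at most $d$, and $n=|V|$. Each $Q_x$ carries a Mal'tsev operation $\mu$ that is \emph{not} given. The following description of a closed set uses $\mu$ on some coordinates only.

\begin{defi}[Presentation]
A \emph{presentation} of a nonempty closed set $Z\subseteq\prod_{x\in V}Q_x$ is a partition of $V$ into \emph{known}, \emph{free} and \emph{dependent} coordinates, $V=K\cup F\cup H$, such that:
\begin{enumerate}
\item[\textbf{P$_1$:}] We are given the table of $\mu$ on $Q_x$ for each $x\in K$, and a frame of $\pr_KZ$ for some ordering of $K$.
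\item[\textbf{P$_2$:}] $\pr_{K\cup F}Z=\pr_KZ\times\prod_{x\in F}Q_x$.
\item[\textbf{P$_3$:}] For each $x\in H$ we are given a coordinate $y\in K\cup F$ and the table of a map $\sigma_x:Q_y\to Q_x$, such that $z_x=\sigma_x(z_y)$ for all $z\in Z$.
\end{enumerate}
For $Z'\subseteq Z$, an \emph{extension query} specifies values for some of the coordinates in $K\cup F$. Its answer is a tuple of $Z'$ with those values, or the report that there is none.
\end{defi}

A presentation has size $\operatorname{poly}(n,d)$. The full product has a presentation with $F=V$.

\subsection{Answering Extension Queries}

\begin{lemm}\label{extension}
Suppose we are given a presentation of $Z$, a black box for a compatible map $\varphi$ on $Z$ with at most $q$ values, and a membership test for a set $S$. Then an extension query for $Z'=\varphi^{-1}(S)$ can be answered with $\operatorname{poly}(n,d,q)$ steps and calls to the black box.
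\end{lemm}
\begin{proof}
By \textbf{P$_3$}, the projection from $Z$ to $\pr_{K\cup F}Z$ is a bijection with an efficiently computable inverse. It commutes with $\mu$, so we identify the two sets.

Impose the specified values on the coordinates in $K$, one at a time, by Lemma~\ref{known}(b) with $\varphi$ replaced by a coordinate map. This uses $\mu$ only on $K$. If the result is empty, we are done. Otherwise we have a frame of a closed set $Y\subseteq\pr_KZ$. For $x\in F$, let $C_x$ consist of the specified value if there is one, and let $C_x=Q_x$ otherwise. By \textbf{P$_2$}, the tuples of $Z$ with the specified values form the set $Y\times\prod_{x\in F}C_x$. It suffices to find one tuple for each value that $\varphi$ takes on this set.

Write $F=\{x_1,\ldots,x_r\}$ and fix $c\in\prod_{x\in F}C_x$. For $0\le i\le r$, let $Y_i$ be the set of tuples in $Y\times\prod_{x\in F}C_x$ that agree with $c$ on $x_{i+1},\ldots,x_r$. We compute sets $W_i\subseteq Y_i$ with $|W_i|\le q$ and $\varphi(W_i)=\varphi(Y_i)$.

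The map $y\mapsto\varphi(y,c)$ is compatible on $Y$, because $\mu(c,c,c)=c$. So Lemma~\ref{known}(a) gives $W_0$. For $i\ge1$, form all tuples $w[x_i\leftarrow b]$ with $w\in W_{i-1}$ and $b\in C_{x_i}$. Keep one for each $\varphi$-value, and call the resulting set $W_i$.

To see that no value is missed, fix $o\in Y_0$. Every tuple of $Y_i$ has the form $z[x_i\leftarrow b]$ with $z\in Y_{i-1}$ and $b\in C_{x_i}$. Since $z$ and $o$ agree at $x_i$, the Mal'tsev identities give
\[
z[x_i\leftarrow b]=\mu\big(z,\;o,\;o[x_i\leftarrow b]\big).
\]
All three arguments lie in $Z$. By compatibility, $\varphi(z[x_i\leftarrow b])$ depends only on $\varphi(z)$ and $b$. We may therefore replace $z$ by the member of $W_{i-1}$ with the same $\varphi$-value. This proves $\varphi(W_i)=\varphi(Y_i)$.

Finally, return a tuple $w\in W_r$ with $\varphi(w)\in S$, if there is one.
\end{proof}

\subsection{Restoring a Presentation}

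Case 2 of the next proof uses the parallelogram configuration that is familiar from the study of critical relations \cite{KS}. We use it to read off the table of $\mu$.

\begin{lemm}\label{restore}
Suppose we are given a presentation of $Z$ and can make extension queries for a nonempty closed set $Z'\subseteq Z$. With $\operatorname{poly}(n,d)$ steps and queries, we can find one of the following:
\begin{enumerate}
\item[\textbf{\emph{O}}$_1$:] a coordinate $x$ with $\pr_xZ'\ne Q_x$, together with the set $\pr_xZ'$;
\item[\textbf{\emph{O}}$_2$:] a coordinate $x$ and a congruence of $Q_x$ that is neither equality nor the full relation;
\item[\textbf{\emph{O}}$_3$:] a presentation of $Z'$.
\end{enumerate}
\end{lemm}
\begin{proof}
For each $x\in K\cup F$ and $a\in Q_x$, ask for a tuple $z^{x,a}\in Z'$ whose $x$th coordinate is $a$. If one of these queries fails, return \textbf{O$_1$}. So assume $\pr_xZ'=Q_x$ for all $x\in K\cup F$.

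We write $\Fork(x,J)$ for $\Fork_{Z'}(x,J)$, where $x\in K\cup F$ and $J\subseteq(K\cup F)\setminus\{x\}$. This is a congruence of $Q_x$, and we can compute it with $d^2$ queries. Indeed, by \eqref{forkblock}, it contains $(a,b)$ if and only if some tuple of $Z'$ agrees with $z^{x,a}$ on $J$ and has the value $b$ at $x$. If any relation that we compute is neither equality nor full, we return \textbf{O$_2$}. From now on, assume this does not happen.

We now move coordinates from $F$ to $K$ or $H$. The set $K\cup F$ never grows, so all the queries below are allowed. Condition \textbf{P$_3$} holds for $Z'$ at the start, because $Z'\subseteq Z$, and we maintain it.

Suppose that $\Fork(x,(K\cup F)\setminus\{x\})$ is not full for some $x\in F$. Then it is equality, and $|Q_x|\ge2$. Start with $J=(K\cup F)\setminus\{x\}$. Examine each $y\in J$ once, and delete it if $\Fork(x,J\setminus\{y\})$ is equality. Fork relations only grow as $J$ shrinks, so at the end
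\begin{equation}\label{minimal}
\text{$\Fork(x,J)$ is equality, and $\Fork(x,J\setminus\{y\})$ is full for every $y\in J$.}
\end{equation}
The set $J$ is nonempty, since $\Fork(x,\emptyset)$ is full. There are two cases.

\medskip\noindent\textbf{Case 1: $J=\{y\}$.}
On $Z'$, the coordinate $x$ is a function $\sigma_x$ of the coordinate $y$. We read its table from the tuples $z^{y,a}$ and move $x$ to $H$. Any dependent coordinate that was given as a function of $x$ becomes a function of $y$, by composing its table with $\sigma_x$.

\medskip\noindent\textbf{Case 2: $|J|\ge2$.}
Choose distinct $y,y'\in J$. We compute $\mu(a,b,c)$ for arbitrary $a,b,c\in Q_x$. Let $z=z^{x,b}$. By \eqref{minimal} and \eqref{forkblock}, there are tuples $u,v\in Z'$ such that
\[
u_x=a,\quad u_{J\setminus\{y\}}=z_{J\setminus\{y\}},\qquad\text{and}\qquad
v_x=c,\quad v_{J\setminus\{y'\}}=z_{J\setminus\{y'\}}.
\]
Two queries find them. The tuple $w=\mu(u,z,v)$ lies in $Z'$, and the Mal'tsev identities give
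\[
w_y=\mu(u_y,z_y,z_y)=u_y,\qquad w_{y'}=\mu(z_{y'},z_{y'},v_{y'})=v_{y'},\qquad
w_{J\setminus\{y,y'\}}=z_{J\setminus\{y,y'\}}.
\]
So we know $w_J$ without knowing $\mu$. Ask for a tuple of $Z'$ with these values on $J$. Since $\Fork(x,J)$ is equality, its $x$th coordinate is $w_x=\mu(a,b,c)$. In this way we obtain the whole table of $\mu$ on $Q_x$, and we move $x$ to $K$.

\medskip
In both cases $F$ loses an element. After at most $n$ rounds, $\Fork(x,(K\cup F)\setminus\{x\})$ is full for every $x\in F$. By \eqref{forkblock}, we can then change any free coordinate of a tuple in $\pr_{K\cup F}Z'$ arbitrarily and remain in this set. This gives \textbf{P$_2$}.

It remains to find a frame of $\pr_KZ'$. Order $K$. For $x\in K$ and $a,b\in Q_x$, ask for a tuple of $Z'$ that agrees with $z^{x,a}$ on the coordinates of $K$ before $x$ and has the value $b$ at $x$. If there is one, pair $z^{x,a}$ with it and restrict both to $K$. By \eqref{forkblock}, these pairs form a frame. This gives \textbf{P$_1$}, and we return \textbf{O$_3$}.
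\end{proof}

\section{Proof of Lemma~\ref{reduction}}\label{app:reduce}

Let $I$ have a set $V$ of $n$ variables and constraints $c_1,\ldots,c_N$, and let $d=|D|$. We may assume $k\le d$. It suffices to decide satisfiability. A solution can then be found by replacing the domains with singletons one at a time, which keeps the instance $\mu$-closed and of width at most $k$. If some domain is empty, we reject at once.

\subsection{Definition of the Block Variables}

The algorithm works in \emph{phases}. At the start of each phase it has a domain $A_x$ and an equivalence relation $\theta_x$ on $A_x$ for every $x\in V$, such that:
\begin{enumerate}
\item[\textbf{D$_1$:}] Each $A_x$ is a nonempty closed subset of the original domain of $x$. Restricting $I$ to these domains does not change its set of solutions.
\item[\textbf{D$_2$:}] Each $\theta_x$ is a congruence of $A_x$, and it has at least two blocks if $|A_x|\ge2$.
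\end{enumerate}
Initially $A_x$ is the original domain and $\theta_x$ is equality. By \textbf{D$_2$} and $k\ge2$, every block is a closed set of size at most $k-1$.

Let $Q_x$ be the set of blocks of $\theta_x$, with the operation induced by $\mu$. For $0\le j\le N$, let $X_j\subseteq\prod_xA_x$ be the set of assignments that satisfy $c_1,\ldots,c_j$. For $s\in X_j$, let $\bar s\in\prod_xQ_x$ be the tuple of the blocks that contain its values. Put
\[
Z_j=\{\bar s:s\in X_j\}.
\]
The sets $X_j$ and $Z_j$ are closed, and $Z_0=\prod_xQ_x\supseteq Z_1\supseteq\cdots\supseteq Z_N$. The instance $I$ is satisfiable if and only if $Z_N\ne\emptyset$. A phase tries to compute presentations of $Z_0,Z_1,\ldots,Z_N$ in turn, starting from the presentation of $Z_0$ in which all coordinates are free.

\subsection{Construction of $Z_{j+1}$ from $Z_j$}

Suppose we have a presentation of $Z_j$, and let $c_{j+1}=(x,y,R)$. For $z\in Z_j$, define
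\[
\varphi(z)=\big\{(s_x,s_y):s\in X_j\ \text{and}\ \bar s=z\big\}.
\]
The relation $\{(\bar s,(s_x,s_y)):s\in X_j\}$ is closed, and its first projection is $Z_j$. By Lemma~\ref{blocks}, the map $\varphi$ is compatible on $Z_j$, and its distinct values are disjoint nonempty subsets of $A_x\times A_y$. So it has at most $k^2$ values. Furthermore,
\[
Z_{j+1}=\{z\in Z_j:\varphi(z)\cap R\ne\emptyset\}.
\]

We can evaluate $\varphi(z)$ with at most $k^2$ oracle queries. For $a\in z_x$ and $b\in z_y$, with $a=b$ if $x=y$, take the constraints $c_1,\ldots,c_j$. Give $x$ the domain $\{a\}$, give $y$ the domain $\{b\}$, and give every other variable $v$ the domain $z_v$. This instance is $\mu$-closed and has width at most $k-1$. It is satisfiable if and only if $(a,b)\in\varphi(z)$. These are the only oracle queries that \Reduce{} makes.

By Lemma~\ref{extension}, we can now answer extension queries for $Z_{j+1}$. If the query with no specified values fails, then $Z_{j+1}$ is empty and we reject. Otherwise we apply Lemma~\ref{restore} to $Z_{j+1}\subseteq Z_j$, and act on its outcome.
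\begin{enumerate}
\item[\textbf{O$_1$:}] We have a variable $v$ with $\pr_vZ_{j+1}\ne Q_v$. Replace $A_v$ by the union of the blocks in $\pr_vZ_{j+1}$. This is a nonempty closed proper subset of $A_v$, and it contains $s_v$ for every solution $s$ of $I$. Reset $\theta_v$ to equality and start a new phase.
\item[\textbf{O$_2$:}] We have a congruence of some $Q_v$ that is neither equality nor full. Replace $\theta_v$ by its preimage in $A_v$. This is a strictly coarser congruence that still has at least two blocks. Start a new phase.
\item[\textbf{O$_3$:}] We have a presentation of $Z_{j+1}$, and we continue with the next constraint.
\end{enumerate}
Conditions \textbf{D$_1$} and \textbf{D$_2$} are maintained in all cases. If a phase reaches a presentation of $Z_N$, then $Z_N$ is nonempty and we accept.

\subsection{The Running Time}

For a fixed variable $v$, outcome \textbf{O$_1$} occurs at most $k-1$ times. These occurrences divide the run into at most $k$ periods, and in each period \textbf{O$_2$} occurs at most $k-2$ times for $v$. So there are at most $nk^2+1$ phases, each with at most $N$ steps.

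Step $j+1$ uses only the stored presentation of $Z_j$ and direct calls to the oracle; it never calls an earlier step. By Lemmas~\ref{extension} and~\ref{restore} with $q=k^2\le d^2$, it takes time polynomial in $d+\|I\|$. This proves Lemma~\ref{reduction}. \qed

\end{document}
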